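\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\bbR{{\mathbb R}}
\def\bbT{{\mathbb T}}
\def\bbP{{\mathbb P}}
\def\div{\operatorname{div}}
\def\Def{\operatorname{Def}}
\def\curl{\operatorname{curl}}
\def\id{{\rm Id}}
\def\cA{{\mathcal A}}
\def\cH{{\mathcal H}}
\def\cU{{\mathcal U}}
\def\cX{{\mathcal X}}
\def\rB{{\rm B}}
\def\rX{{\rm X}}
\def\ve{\varepsilon}
\def\p{\partial}
\def\wG{\widetilde{\Gamma}}

\title[Global regularity of 2-dimensional two-phase flow]{Global regularity of 2-dimensional two-phase Navier-Stokes flow with surface tension and interface mobility for arbitrary data}
\author{Claude}
\date{Autonomous unpublished manuscript}

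\begin{document}

\begin{abstract}
We prove that the two-phase Navier-Stokes equations with surface tension and matched densities on the 2-dimensional torus have a unique global solution for data of any size, provided that the interface has a positive mobility, however small. The two viscosities are arbitrary, and the data need not satisfy any compatibility condition. The interface never touches itself and never forms a corner or a cusp. The only singular events are the disappearances of closed drops, each at a round point and at a time determined by its initial area. The main step extends Grayson's theorem to curve shortening with a divergence-free drift in $L^q_tL^\infty_x$, $q>2$.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}
\subsection{The equations}
Two viscous incompressible fluids of unit density occupy open subsets $\Omega^+(t)$ and $\Omega^-(t)$ of the torus $\bbT^2=\bbR^2/\mathbb Z^2$. They are separated by an interface $\Gamma(t)$, which is a finite union of disjoint simple closed curves. With $u$ the velocity and $\Pi$ the pressure, we study
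\begin{subequations}\label{NS}
\begin{alignat}{2}
u_t+(u\cdot\nabla)u+\nabla\Pi&=\mu^\pm\Delta u+f^\pm\qquad&&\text{in}\quad\Omega^\pm(t)\,,\\
\div u&=0&&\text{in}\quad\Omega^\pm(t)\,,\\
[u]=0\,,\quad[\mu\Def u-\Pi\,\id]\,n&=\sigma Hn&&\text{on}\quad\Gamma(t)\,,\\
V&=u\cdot n+mH&&\text{on}\quad\Gamma(t)\,,\\
(u,\Omega^+)&=(u_0,\Omega_0^+)&&\text{at}\quad t=0\,.
\end{alignat}
\end{subequations}
Here $\Def u=\nabla u+\nabla u^{\rm T}$, $[g]=g^+-g^-$, $n$ is the outer unit normal of $\Omega^+(t)$, $Hn$ is the curvature vector, and $V$ is the normal velocity of the interface. The viscosities $\mu^\pm$ and the surface tension $\sigma$ are positive constants, and the forces $f^\pm$ are smooth on $[0,\infty)\times\bbT^2$. The constant $m$ is the mobility. By (\ref{NS}c,d), fluid crosses the interface at a rate proportional to the jump of the normal stress; the classical impermeable interface is the case $m=0$.

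For a single fluid in a fixed planar domain, solutions of any size are globally regular. We show that the same is true of (\ref{NS}) for every $m>0$, apart from the disappearance of drops which (\ref{NS}d) forces. The case $m=0$ is not settled here.

\subsection{Some prior results}
For viscous flow with surface tension, regular solutions are known mostly for short times or near equilibria. Our starting point is the work of Cheng, Lin \& Su \cite{CLS}, who solved the planar one-fluid problem locally in time for $H^1$ velocities and $H^2$ boundaries, without compatibility conditions. With one fluid no general global theorem can hold, since the boundary may touch itself; see \cite{CCFGG,CS} and, with surface tension, \cite{GG}. For two fluids and $m=0$, local solvability and the stability of equilibria are proved in \cite{PS,KPW}. For large data, Abels \cite{Abels} constructed global solutions whose interface is only a varifold. Without surface tension, Gancedo \& Garc\'ia-Ju\'arez \cite{GGJ} proved global regularity in the plane when the viscosities are close to each other.

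The model with $m>0$ was studied by Liu, Sato \& Tonegawa \cite{LST}. They constructed global weak solutions for power-law fluids with exponent larger than $(d+2)/2$, which in dimension $d=2$ just excludes Newtonian fluids. For a prescribed planar velocity in the critical energy class, Liu \& Tonegawa \cite{LT} constructed a flow in the sense of Brakke. Abels \& Moser \cite{AM} proved local existence of strong solutions of the coupled Newtonian system. That system is the sharp interface limit of the Navier-Stokes/Allen-Cahn equations for as long as it has a smooth solution \cite{AF,HL}. As far as we know, how long this is had not been determined.

When $u=0$, (\ref{NS}d) is curve shortening, and embedded closed plane curves shrink to round points by the theorems of Gage \& Hamilton \cite{GH} and Grayson \cite{Grayson}. Oaks \cite{Oaks} treated equations with smooth lower order terms. For rough drifts there is the partial regularity theory of Kasai \& Tonegawa \cite{KT}, which assumes multiplicity one.

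\subsection{The difficulties}
The usual way to keep two pieces of an interface apart is the maximum principle, and it needs a velocity which is essentially Lipschitz. No such bound is available here. The force is concentrated on the interface and the viscosity jumps across it, so a Lipschitz bound for $u$ depends on the geometry that we are trying to control. The energy gives only $u\in L^2_tH^1_x$, which is scale invariant and does not even make $u$ bounded.

We break this circle in three steps. First, Huisken's monotonicity formula \cite{Huisken}, with a center that is carried by the fluid, bounds the length of $\Gamma(t)$ in each ball by a multiple of the radius. Second, this bound and a perturbation argument of Meyers type \cite{Meyers} give $\nabla u\in L^q_{t,x}$ for some $q>2$, whatever the shape of the phases. Third, we prove Grayson's theorem for divergence-free drifts in $L^q_tL^\infty_x$.

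The third step uses no derivative of $u$. Because $\div u=0$, the drift enters the equation for the gap between two nearby sheets as the derivative of a flux, and this flux is proportional to the gap. A weighted mean of the logarithm of the gap then shows that the gap cannot close as fast as a singularity would require. The idea of excluding multiple sheets through their separation is known for mean curvature flow without drift; see Li \& Wang \cite{LW} and Bamler \& Kleiner \cite{BK}.

\subsection{Outlines}
Section \ref{sec:ALE} transfers (\ref{NS}) to a fixed interface. Section \ref{sec:prelim} contains the function spaces and several lemmas, and Section \ref{sec:main} states the results. Local solutions are constructed in Section \ref{sec:local}. The first two steps above are carried out in Section \ref{sec:est} and the third in Section \ref{sec:curve}. Section \ref{sec:global} completes the proof. Three of the lemmas are proved in the appendices.

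\section{The ALE formulation}\label{sec:ALE}
Replacing $(t,u)$ by $(mt,u/m)$ changes only $\mu^\pm$, $\sigma$ and $f^\pm$. In all proofs we therefore take $m=1$. We write $\mu$ and $f$ for the functions equal to $\mu^\pm$ and $f^\pm$ in $\Omega^\pm(t)$. The weak form of (\ref{NS}a-c) is that $\div u=0$ and
\begin{equation}\label{weak}
\langle u_t,\varphi\rangle+\int_{\bbT^2}(\mu\Def u-u\otimes u):\nabla\varphi\,dx=\sigma\int_{\Gamma(t)}Hn\cdot\varphi\,ds+\int_{\bbT^2}f\cdot\varphi\,dx
\end{equation}
for almost every $t$ and all smooth divergence-free $\varphi$.

\subsection{A map $\psi$ that fixes the interface}\label{sec:psi}
Let $\Gamma_0$ be a compact embedded $C^1$ curve, possibly disconnected. Fix a smooth vector field transversal to $\Gamma_0$. Flowing a smooth $C^1$-approximation $\Gamma_*$ of $\Gamma_0$ along this field for a fixed short time, we obtain a smooth chart $\rX:S\times(-3,3)\to\bbT^2$, where $S$ is a finite union of circles. In this chart $\Gamma_*=\{y=0\}$ and $\Gamma_0=\{y=h_0(x)\}$. Fix $\zeta\in C_c^\infty(-1,1)$ with $\zeta(0)=1$. For a small function $h$ on $S$ we define $\psi=\psi[h]$ by
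$$
\psi\big(\rX(x,y)\big)=\rX\big(x,y+\zeta(y)h(x)\big)\,,
$$
and as the identity outside the chart. It is a diffeomorphism of $\bbT^2$ which maps $\Gamma_*$ onto the graph of $h$. As $\Gamma_*\to\Gamma_0$ in $C^1$, the quantities $\nabla\rX$, $(\nabla\rX)^{-1}$ and $\p_y\nabla\rX$ stay bounded while $h_0\to0$ in $C^1$. Hence for any $\varsigma>0$ we may arrange that
\begin{equation}\label{small}
\|\nabla\psi[h_0]-\id\|_{L^\infty}<\varsigma\,.
\end{equation}

\subsection{Some geometric identities}
We parametrize a smooth family of curves so that $X_t=Vn$. An arc $I(t)$ is called \emph{tracked} if it is the image of a fixed parameter interval. Write $X_s=(\cos\theta,\sin\theta)$, oriented so that $n=X_s^\perp$, where $(a_1,a_2)^\perp=(-a_2,a_1)$. Then
\begin{equation}\label{geo}
\p_t(ds)=-HV\,ds\,,\qquad\theta_s=H\,,\qquad\theta_t=V_s\,.
\end{equation}
If $V=H+u\cdot n$ and $\div u=0$, the area enclosed by a contractible component satisfies
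\begin{equation}\label{area}
\frac{d}{dt}\,{\rm Area}=-2\pi\,.
\end{equation}

\subsection{The equations in ALE coordinates}
Let $\Gamma(t)$ be the graph of $h(t)$, and let $\psi=\psi[h(t)]$. We set
$$
J=\det\nabla\psi\,,\quad A=(\nabla\psi)^{-1},\quad M=J^{-1}\nabla\psi\,,\quad G=\nabla\psi^{\rm T}M\,,\quad v=u\circ\psi\,.
$$
The curvature $H\circ\psi$ is affine in $h_{xx}$, with coefficients smooth in $(x,h,h_x)$, and (\ref{NS}d) becomes
\begin{equation}\label{heq}
h_t=a(x,h,h_x)h_{xx}+b(x,h,h_x)+c(x,h,h_x)\cdot v|_{\Gamma_*}
\end{equation}
with smooth $a>0$, $b$ and $c$.

As in \cite{CLS} we use the Piola transform $w=M^{-1}v$, which is divergence-free. Let $z(x)$ be smooth and divergence-free, and put $\varphi=(Mz)\circ\psi^{-1}$ and $Y=\psi_t\circ\psi^{-1}$. The local stream function of $\varphi$ is transported by $Y$, so $\langle\varphi_t,u\rangle=\int(\curl u)\,Y^\perp\cdot\varphi\,dx$. Moreover $\int u\cdot\varphi\,dx=\int Gw\cdot z\,dx$, and $(u\cdot\nabla)u$ equals $(\curl u)u^\perp$ up to a gradient. Thus, with $\bbP$ the Leray projection, the unknown
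$$
W=\bbP(Gw)
$$
satisfies
\begin{equation}\label{ALE}
\begin{aligned}
\langle W_t,z\rangle&+\int_{\bbT^2}\Big[\mu_*J\Def_\psi v:\nabla_\psi(Mz)+(\curl_\psi v)(v-\psi_t)^\perp\cdot(\nabla\psi\,z)\Big]dx\\
&=\sigma\int_{\Gamma_*}(H\circ\psi)\,z\cdot N\,ds+\int_{\bbT^2}(f\circ\psi)\cdot(\nabla\psi\,z)\,dx\,.
\end{aligned}
\end{equation}
Here $N$ is the normal of $\Gamma_*$, the subscript $\psi$ means that $\nabla v$ is replaced by $(\nabla v)A$, and $\mu_*=\mu\circ\psi$ does not depend on $t$ or $h$. We write (\ref{ALE}) as
\begin{equation}\label{Weq}
W_t-\bbP\div(\mu_*\Def W)=\bbP(F_1+F_2)\,.
\end{equation}
The functional $\langle F_1,z\rangle$ is the right-hand side of (\ref{ALE}) plus
$$
\int_{\bbT^2}\mu_*\big[\Def W:\nabla z-\Def_\psi v:(\nabla\psi\,\nabla z\,A)\big]dx\,.
$$
The function $F_2$ collects the remaining terms. Each of them is a product of a smooth function of $\nabla\psi$ (possibly times $\mu_*$), a component of $\nabla v$, and a component of $\nabla M$, $v$ or $\psi_t$.

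\section{Notation and preliminary results}\label{sec:prelim}
\subsection{The spaces $\cU(T)$, $\cH(T)$, $\cX(T)$, $\cA(T)$}
Let $\alpha\in(0,1)$ be the regularity of the data, and let $q_0>2$ be the number in Lemma \ref{lem:Stokes} below. We fix finite positive exponents with
\begin{equation}\label{exponents}
2<q<\min\Big\{q_0,\frac83\Big\},\qquad2-\frac4q<\alpha\,,\qquad\frac1p+\frac1q<\frac12\,,\qquad\frac1r=\frac1q-\frac1p\,.
\end{equation}
Let $\rB=W^{1-2/q,q}(\bbT^2)$ and $1/r_0=2/q-1/2$. Then
$$
H^\alpha(\bbT^2)\subset\rB\subset L^{r_0}\subset L^r,\qquad C^{1,\alpha}(S)\subset B^{2-2/q}_{p,q}(S)\subset C^1(S)\,.
$$
On the time interval $[0,T]$ we use
\begin{alignat*}{2}
\cU(T)&=L^q_tW^{1,q}_x\cap W^{1,q}_tW^{-1,q}_x\,,\qquad&\cX(T)&=L^q_tW^{1,q}_x\cap C_tL^r_x\,,\\
\cH(T)&=L^q_tW^{2,p}(S)\cap W^{1,q}_tL^p(S)\,,\qquad&\cA(T)&=C_{t,x}\cap L^q_tW^{1,p}_x\,,
\end{alignat*}
where $\|g\|_{\cA}=\sup|g|+\|\nabla g\|_{L^q_tL^p_x}$. By the trace theorem, $\cU\subset C_t\rB$ and $\cH\subset C_tB^{2-2/q}_{p,q}$; for functions vanishing at $t=0$ the constants do not depend on $T$. By the H\"older and Gagliardo-Nirenberg inequalities, $\cA$ is an algebra and, for some $\ve>0$,
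\begin{equation}\label{module}
\|gv\|_{\cX}\le C\|g\|_{\cA}\|v\|_{\cX}\,,\qquad\|v\|_{L^q_tL^\infty_x}\le CT^{\ve}\|v\|_{\cX}\,.
\end{equation}

A family of embedded curves is \emph{of class $\cH$} if, locally in space and time, it is a graph in smooth coordinates with the regularity of $\cH$. Since such graphs are in $C_tC^1_x$, the chain rule shows that this does not depend on the coordinates.

\begin{definition}\label{def:solution}
A solution of {\rm(\ref{NS})} consists of a velocity $u$, of class $\cU$ on compact time intervals, and of phases $\Omega^\pm(t)$, continuous in measure and separated by $\Gamma(t)=\bigcup_{j:\,T_j>t}\Gamma_j(t)$. The finitely many $\Gamma_j(t)$ are disjoint simple closed curves. Each is of class $\cH$ on compact subintervals of $[0,T_j)$, and its diameter tends to zero as $t\to T_j$ if $T_j<\infty$. We require $\div u=0$, {\rm(\ref{weak})} and {\rm(\ref{NS}d,e)}.
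\end{definition}

The passage between (\ref{weak}) and (\ref{ALE}) is valid in both directions for $h\in\cH$ and $v\in\cX$. Indeed, $\psi$ and $\psi^{-1}$ are in $C_tC^1_x$, and their second derivatives in $x$ and first derivatives in $t$ are in $L^q_tL^p_x$. The unknowns and the transformed test fields thus lie in $L^2_tH^1_x\cap C_tL^2_x$, with time derivatives in $L^2_tH^{-1}_x+L^1_tL^2_x$, and the product rule holds in this class. Finally, $u\in\cX$ and (\ref{weak}) imply $u\in\cU$.

\subsection{The Stokes equations with measurable viscosity}
The following lemma is proved in Appendix \ref{app:Stokes}.

\begin{lemma}\label{lem:Stokes}
There is $q_0>2$, depending only on $\mu^\pm$, with the following property. Let the exponents satisfy {\rm(\ref{exponents})}, let $T\le1$, and let $\mu(t,x)$ be measurable with values between $\mu^+$ and $\mu^-$. Then the energy solution of
$$
v_t-\bbP\div(\mu\Def v)=\bbP(F_1+F_2)\,,\qquad\div v=0\,,\qquad v(0)=v_0
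$$
satisfies, with $1/\ell=1/q+1/p$,
$$
\|v\|_{\cX}\le C\Big[\|v_0\|_{\rB}+\|F_1\|_{L^q_tW^{-1,q}_x}+T^{\frac12-\frac1p-\frac1q}\|F_2\|_{L^{q/2}_tL^\ell_x}\Big].
$$
If $F_2=0$, the same bound holds for $\|v\|_{\cU}+\sup_t\|v\|_{\rB}$. The constant depends only on $\mu^\pm$, $p$ and $q$.
\end{lemma}

\subsection{A trace inequality}
Whenever we use balls or Gaussian weights, curves and functions on $\bbT^2$ are identified with their periodic lifts to $\bbR^2$. We write $B_R=B(0,R)$. For a compact $C^1$ curve $\Gamma\subset\bbT^2$ and a function $g$, let
$$
\Lambda(\Gamma)=\sup_{x\in\bbR^2,\ 0<\varrho\le1}\frac{{\rm length}\big(\Gamma\cap B(x,\varrho)\big)}{\varrho}\,,\qquad I_\delta g(x)=\int_{B(x,\delta)}\frac{|g(y)|}{|x-y|}\,dy\,.
$$

\begin{lemma}\label{lem:trace}
For $2\le\gamma\le3$ and $0<\delta\le4$,
$$
\|I_\delta g\|_{L^2(\Gamma)}\le C\Lambda(\Gamma)^{1/2}\,\delta^{2/\gamma-1/2}\,\|g\|_{L^{\gamma'}(\bbT^2)}\,.
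$$
\end{lemma}
\begin{proof}
Let $\|g\|_{L^{\gamma'}}=1$ and $k_\varrho(x)=\varrho^{-2/\gamma}\int_{B(x,\varrho)}|g|$. By H\"older's inequality $k_\varrho^{\gamma'}\le C\int_{B(x,\varrho)}|g|^{\gamma'}\le C$. Since $\gamma'\le2$, Fubini's theorem gives $\int_\Gamma k_\varrho^2\,ds\le C\Lambda\varrho$. It remains to note that $I_\delta g\le C\sum\varrho^{2/\gamma-1}k_\varrho$, where the sum is over $\varrho=2^{-j}\delta$, $j\ge0$.
\end{proof}

\subsection{The monotonicity formula with a moving center}
Let $\Gamma(t)$ be smooth and satisfy $V=H+u\cdot n$. Given a time $t_*$ and a Lipschitz path $\xi(t)$, we set, for $t<t_*$,
$$
\rho=\frac{1}{\sqrt{4\pi(t_*-t)}}\exp\Big(-\frac{|x-\xi(t)|^2}{4(t_*-t)}\Big),\qquad Z=H+\frac{(x-\xi(t))\cdot n}{2(t_*-t)}\,.
$$
If $u=0$ and $\xi$ is constant, then $\frac{d}{dt}\int\rho\,ds=-\int Z^2\rho\,ds$ by \cite{Huisken}. By (\ref{geo}), an additional normal velocity $g$ contributes $-\int Zg\rho\,ds$. In the frame of $\xi$ we have $g=(u-\dot\xi)\cdot n$. Therefore
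\begin{equation}\label{mono}
\frac{d}{dt}\int_{\Gamma(t)}\rho\,ds\le-\frac12\int_{\Gamma(t)}Z^2\rho\,ds+\frac12\int_{\Gamma(t)}|u-\dot\xi|^2\rho\,ds\,.
\end{equation}
The same holds for any union of components of the lift.

\subsection{Two lemmas on tracked arcs}
In these lemmas the curves are smooth families of properly embedded curves in $\bbR^2$. Each arc is treated by itself, so other sheets may lie arbitrarily close to it. The proofs are in Appendix \ref{app:arcs}.

\begin{lemma}\label{lem:move}
For each $R\ge1$ there are $C,\ve_0>0$ such that the following holds. Let $I(t)\subset\Gamma(t)$, $0\le t<t_1\le1$, be a tracked arc or closed curve. Suppose that $I(0)\subset B_R$ has length at least $1$, and that
$$
\int_0^{t_1}\int_{\Gamma(t)\cap B_{R+1}}(H^2+V^2)\,ds\,dt\le\ve\le\ve_0\,.
$$
Then the length of each tracked subarc changes by at most $\ve$, and each point of $I$ moves by at most $C\ve^{1/3}$.
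\end{lemma}

\begin{lemma}\label{lem:flat}
Let $K\ge1$ and $2<q<\infty$. Let $\Gamma_k(t)$, $0\le t<t_k\le1$, satisfy $V=H+u_k\cdot n$ and have uniformly bounded length in $B_{K+4}$. Suppose that
$$
\|u_k\|_{L^q_tL^\infty_x}+\int_0^{t_k}\int_{\Gamma_k(t)\cap B_{K+4}}H^2\,ds\,dt\to0\,.
$$
Let $I_k(t)\subset\Gamma_k(t)$ be tracked arcs such that $I_k(0)$ converges in $C^1$ to the segment $[-K-2,K+2]\times\{0\}$. Then for large $k$ and all $t<t_k$, the set $I_k(t)\cap\{|x_1|<K\}$ is the graph of a function $g_k(t,\cdot)$ on $(-K,K)$, and $\sup_t\|g_k(t)\|_{C^1}\to0$.
\end{lemma}

\section{Main Theorem}\label{sec:main}
\begin{theorem}\label{thm:main}
Let $\mu^+,\mu^-,\sigma,m>0$ and $0<\alpha<1$. Let $u_0\in H^\alpha(\bbT^2)$ be divergence-free, and let $\Omega_0^+\subset\bbT^2$ be an open set of class $C^{1,\alpha}$. Then {\rm(\ref{NS})} has a unique solution on $[0,\infty)$ in the sense of Definition {\rm\ref{def:solution}}. It has the following properties.
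\begin{enumerate}
\item If $\Gamma_j(0)$ is not contractible, then $T_j=\infty$.
\item If $\Gamma_j(0)$ bounds a disc of area $a_j$, then $T_j=a_j/(2\pi m)$. There is a point $x_j\notin\Gamma(T_j)$ such that $(\Gamma_j(t)-x_j)/\sqrt{2m(T_j-t)}$ converges to the unit circle in the Hausdorff distance as $t\to T_j$.
\item For all $t>0$ other than the $T_j$, the interface is embedded and of class $C^\infty$, and $u$ is of class $C^\infty$ in each phase up to the interface.
\item Suppose that $f^\pm=0$, and let $\bar u$ be the mean of $u_0$. As $t\to\infty$, $u\to\bar u$ in $L^2$, and each remaining curve $\Gamma_j(t)-t\bar u$ converges to a closed geodesic in the Hausdorff distance. Both rates are exponential.
\end{enumerate}
\end{theorem}

The geometric part of the proof does not use the momentum equation, and we state it separately.

\begin{theorem}\label{thm:curve}
Let $2<q<\infty$ and $T<\infty$. Let $u$ be continuous and divergence-free on $[t_0,T)\times\bbT^2$, with $u\in L^q(t_0,T;L^\infty)$. Let $\Gamma(t)$, $t_0\le t<T$, be a smooth family of compact embedded curves with $V=H+u\cdot n$. Then each contractible component whose enclosed area tends to zero shrinks to a round point, as in Theorem {\rm\ref{thm:main}(2)}. The union of the other components extends to $t=T$ as a family of embedded curves of class $\cH$, for every finite $p$ with $1/p+1/q<1/2$, and its limit avoids these points.
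\end{theorem}

\begin{remark}
The data may have any size, and may be arbitrarily close in regularity to the scale invariant class $L^2\times C^1$. In particular the class $H^1\times H^2$ of {\rm\cite{CLS}} is included. If no component is contractible, as for layered fluids, then the area of each phase is conserved and the solution is smooth for all $t>0$. This remains true under an unstable buoyancy force of any strength.
\end{remark}

\begin{remark}
Theorem {\rm\ref{thm:curve}} is false without incompressibility. A continuous field equal to $(0,-{\rm sgn}(x_2)|x_2|^{1/2})$ near $\{x_2=0\}$ makes two horizontal lines collide in finite time.
\end{remark}

\begin{remark}
Our estimates degenerate as $m\to0$, and they do not decide whether the impermeable problem is globally regular.
\end{remark}

\section{The construction of solutions}\label{sec:local}
\begin{proposition}\label{prop:local}
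Let $u_0\in\rB$ be divergence-free, and let the initial interface be embedded and of class $B^{2-2/q}_{p,q}$. Then {\rm(\ref{NS})} has a solution on some interval $[0,T]$ in which no component disappears, and any two solutions agree near $t=0$. The time $T$ can be chosen uniformly for nearby data. For $0<t<T$ the solution is smooth in the sense of Theorem {\rm\ref{thm:main}(3)}.
\end{proposition}

\subsection{The fixed-point argument}
Choose a chart satisfying (\ref{small}), with $\varsigma$ to be fixed below. The initial value $W_0=\bbP\big(\nabla\psi_0^{\rm T}(u_0\circ\psi_0)\big)$, where $\psi_0=\psi[h_0]$, belongs to $\rB$ and depends continuously on the data. This follows from the characterization of Besov spaces by differences $\Delta_y$ and the inequality
$$
\|\Delta_y(gv)\|_{L^q}\le\|g\|_{L^\infty}\|\Delta_yv\|_{L^q}+\|\Delta_yg\|_{L^p}\|v\|_{L^r}\,.
$$

The function $a_0=a(x,h_0,\p_xh_0)$ is positive and H\"older continuous. By maximal regularity \cite{DHP}, the map $h\mapsto(h_t-a_0h_{xx},h(0))$ is an isomorphism from $\cH(T)$ onto $L^q_tL^p_x\times B^{2-2/q}_{p,q}$, and its inverse is bounded uniformly for $T\le1$. Let $\bar h$ solve $\bar h_t=a_0\bar h_{xx}$, and let $\overline W$ solve (\ref{Weq}) with $F_1=F_2=0$, with initial values $h_0$ and $W_0$. We consider pairs $(W,h)$ which have these initial values and satisfy $\div W=0$ and
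\begin{equation}\label{ball}
\|h-\bar h\|_{\cH}+\eta\|W-\overline W\|_{\cX}\le\varrho\,,\qquad\text{where}\quad0<\varrho\le\eta\le1\,.
\end{equation}
Below, $o(1)$ denotes a quantity which tends to zero as $T$ and $\varrho/\eta$ do. Constants $C$ may depend on the chart and the data, while constants $C_0$ do not.

The norms of $\bar h$ in $\cH$ and of $\overline W$ in $L^q_tW^{1,q}_x$ tend to zero with $T$. Hence $\nabla\psi$, $A$, $M$ and $G$ differ from $\id$ by at most $C_0\varsigma+o(1)$ in the supremum norm, and their gradients are $o(1)$ in $L^q_tL^p_x$. By (\ref{module}), the equation $w=W-\bbP((G-\id)w)$ is solved by a Neumann series when $\varsigma$ is small. The field $v=Mw\in\cX$ is linear in $W$, depends smoothly on $h$ with derivative bounded by $C$, and satisfies
\begin{equation}\label{vW}
\|v-W\|_{\cX}\le(C_0\varsigma+o(1))\|W\|_{\cX}\,,\qquad\|\nabla v\|_{L^q_{t,x}}=o(1)\,.
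\end{equation}

We define $\Phi(W,h)=(W',h')$ by solving, with initial values $W_0$ and $h_0$,
\begin{align*}
W'_t-\bbP\div(\mu_*\Def W')&=\bbP(F_1+F_2)\,,\\
h'_t-a_0h'_{xx}&=(a-a_0)h_{xx}+b+c\cdot v\,,
\end{align*}
where the right-hand sides are evaluated at $(W,h)$. The curvature term belongs to $L^q_tW^{-1,q}_x$ by the trace theorem on $\Gamma_*$. Each term of $F_2$ is a bounded function times a product of elements of $L^q_{t,x}$ and $L^q_tL^p_x$, so $F_2\in L^{q/2}_tL^\ell_x$. Thus $\Phi$ is well defined and smooth, by Lemma \ref{lem:Stokes}.

For a variation $(\delta W,\delta h)$ with zero initial value, the first inequality of (\ref{vW}), applied to $\delta W$, gives
\begin{align*}
\|\delta F_1\|_{L^q_tW^{-1,q}_x}&\le(C_0\varsigma+o(1))\|\delta W\|_{\cX}+C\|\delta h\|_{\cH}\,,\\
\|\delta F_2\|_{L^{q/2}_tL^\ell_x}&\le C\big(\|\delta W\|_{\cX}+\|\delta h\|_{\cH}\big)\,.
\end{align*}
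The variation of the right-hand side of the equation for $h'$ is bounded pointwise by
$$
|a-a_0||\delta h_{xx}|+C\|\delta h\|_{C_tC^1_x}\big(1+|h_{xx}|+|v|\big)+C|\delta v|\,.
$$
Since $\sup|a-a_0|=o(1)$, the second inequality of (\ref{module}) and Lemma \ref{lem:Stokes} yield
\begin{align*}
\|\delta W'\|_{\cX}&\le(C_0\varsigma+o(1))\|\delta W\|_{\cX}+C\|\delta h\|_{\cH}\,,\\
\|\delta h'\|_{\cH}&\le o(1)\big(\|\delta W\|_{\cX}+\|\delta h\|_{\cH}\big)\,.
\end{align*}
We fix $\varsigma$ with $C_0\varsigma\le1/4$, then the chart, then $\eta$ with $C\eta\le1/4$, and then $\varrho$ and $T$ so that $\Phi$ has Lipschitz constant $1/2$ in the norm of (\ref{ball}). At $(\overline W,\bar h)$ all right-hand sides tend to zero with $T$. After decreasing $T$, the map $\Phi$ therefore sends the ball into itself and has a unique fixed point.

These choices work for all nearby data, with the same chart and the same $a_0$. Any solution lies in the ball (\ref{ball}) on a short enough interval, which proves local uniqueness. Since solutions are continuous in the trace spaces, two solutions agree as long as no component disappears.

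\subsection{The smoothness of the solution}
We use the parameter trick of Angenent \cite{Angenent}. Let $R_\beta$ be the flow of a smooth vector field on $\bbT^2$ which equals $\p_x$ in the part $|y|\le2$ of the chart. For small $(\lambda,\beta)$, replace the time by $(1+\lambda)t$ and use the ALE map $R_{\beta t}\circ\psi[\tilde h]$. In (\ref{heq}) and (\ref{ALE}) the terms without a time derivative are then multiplied by $1+\lambda$. In addition, the coefficients in (\ref{heq}) are evaluated at $x+\beta t$, and a term $\beta\tilde h_x$ appears. The resulting map $\Phi$ is smooth in $(\lambda,\beta)$, and so is its fixed point, by the implicit function theorem.

By uniqueness, $\tilde h(t,x)=h((1+\lambda)t,x+\beta t)$. Evaluating at a point shows that $h$ is $C^\infty$ for $0<t<T$. Taking $\beta=0$ shows in the same way that $v\in C^\infty((0,T);W^{1,q})$. At each time, $v$ now solves a steady two-phase Stokes system with smooth coefficients and a smooth interface, and the right-hand side is a smooth function of $t$ with values in $L^2$. Elliptic regularity for this transmission problem gains two derivatives in each phase (see \cite{PSbook}). Differentiating in $t$ and iterating, we find that $v$ is smooth in $t$ with values in every $H^k$ of each phase. This proves Proposition \ref{prop:local}. \qed

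\section{The geometry-independent estimates}\label{sec:est}
In this section we consider a solution which is smooth on $[t_0,T)$, where $0<T-t_0\le1$. Constants may depend on the solution at time $t_0$.

\begin{proposition}\label{prop:velocity}
The velocity is of class $\cU$ on $[t_0,T]$. In particular $u\in L^q(t_0,T;L^\infty)$, and $u(t)$ has a limit in $\rB$ as $t\to T$.
\end{proposition}

\subsection{The energy estimate}
Let $L(t)$ be the length of $\Gamma(t)$. Taking $\varphi=u$ in (\ref{weak}) and using (\ref{geo}), we obtain
\begin{equation}\label{energy}
\frac{d}{dt}\Big[\frac12\|u\|_{L^2}^2+\sigma L\Big]+\frac12\int_{\bbT^2}\mu|\Def u|^2dx+\sigma\int_{\Gamma(t)}H^2ds=\int_{\bbT^2}f\cdot u\,dx\,.
\end{equation}
Since $\|\Def u\|_{L^2}^2=2\|\nabla u\|_{L^2}^2$, the inequalities of Gronwall and Ladyzhenskaya give
\begin{equation}\label{energy_bound}
\sup_{t_0\le t<T}\big[\|u\|_{L^2}+L\big]+\int_{t_0}^T\Big[\|\nabla u\|^2_{L^2}+\|u\|_{L^4}^4+\|H\|^2_{L^2(\Gamma(t))}\Big]dt\le C\,.
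\end{equation}

\subsection{The estimate for the length ratio}
Let $\Lambda(t)=\Lambda(\Gamma(t))$, which is locally bounded on $[t_0,T)$. Let $B$ be a ball of radius $\varrho\le2$, and let $u_B$ be the mean of $u$ on $B$. Since $|u-u_B|\le CI_{2\varrho}(\nabla u)$ in $B$, Lemma \ref{lem:trace} with $\gamma=2$ gives
$$
\int_{\Gamma(t)\cap B}|u-u_B|^2ds\le C\Lambda(t)\varrho\,\|\nabla u\|^2_{L^2}\,.
$$
By Poincar\'e's inequality, the means over two such balls whose centers are at distance $k\varrho$ differ by at most $C(1+k)\|\nabla u\|_{L^2}$. Summing over a grid of balls, we find for every $\xi\in\bbR^2$ that
\begin{equation}\label{gauss_trace}
\int_{\Gamma(t)}|u-u_{B(\xi,\varrho)}|^2\,\frac{e^{-|x-\xi|^2/4\varrho^2}}{\varrho}\,ds\le C\Lambda(t)\|\nabla u\|_{L^2}^2\,.
\end{equation}

Fix $t_1\in(t_0,T)$, $x_1\in\bbR^2$ and $\varrho\le1$, and put $t_*=t_1+\varrho^2$. Solve the ordinary differential equation
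$$
\dot\xi(t)=u(t)_{B(\xi(t),\sqrt{t_*-t})}\,,\qquad\xi(t_1)=x_1
$$
backward on $[t_0,t_1]$. Its right-hand side is bounded and Lipschitz in $\xi$. We integrate (\ref{mono}) along this path, use (\ref{gauss_trace}), and take the supremum over $x_1$ and $\varrho$. The result is
$$
\Lambda(t_1)\le C\Lambda(t_0)+C\int_{t_0}^{t_1}\Lambda(t)\|\nabla u\|_{L^2}^2\,dt\,.
$$
By (\ref{energy_bound}) and Gronwall's inequality, $\Lambda$ is bounded on $[t_0,T)$.

\subsection{The estimate for the capillary force}
Let $\varphi$ be smooth, and let $\varphi_\delta$ be its mollification at scale $\delta\le1$. Then $|\varphi-\varphi_\delta|+\delta|\nabla\varphi_\delta|\le CI_\delta(\nabla\varphi)$. We integrate by parts in the term containing $\varphi_\delta$ and apply Lemma \ref{lem:trace} with $\gamma=q$:
\begin{align*}
\Big|\int_{\Gamma(t)}Hn\cdot\varphi\,ds\Big|&\le\|H\|_{L^2}\|\varphi-\varphi_\delta\|_{L^2(\Gamma(t))}+\int_{\Gamma(t)}|\nabla\varphi_\delta|\,ds\\
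&\le C\big(\|H\|_{L^2}+\delta^{-1}\big)\delta^{2/q-1/2}\|\nabla\varphi\|_{L^{q'}}\,.
\end{align*}
With $\delta=(1+\|H\|_{L^2})^{-1}$, the norm of the force in $W^{-1,q}$ is at most $C(1+\|H\|_{L^2})^{3/2-2/q}$. Since $q\le8/3$, we have $q(3/2-2/q)\le2$. By (\ref{energy_bound}) the force belongs to $L^q(t_0,T;W^{-1,q})$.

\subsection{The estimate for $\nabla u$ in $L^q$}
For $t_0\le t_1<t_2<T$, let
$$
E=\|u\|_{L^q(t_1,t_2;W^{1,q})}+\sup_{[t_1,t_2]}\|u\|_{\rB}<\infty\,.
$$
Put $1/q_1=1/q-1/4$. The Gagliardo-Nirenberg inequality $\|u\|_{L^{q_1}}\le C\|u\|_{W^{1,q}}^{1-q/4}\|u\|_{L^{r_0}}^{q/4}$ and the identity $(1-q/4)q_1=q$ give $\|u\|_{L^{q_1}_{t,x}}\le CE$. Hence $\|u\otimes u\|_{L^q_{t,x}}\le C\|u\|_{L^4_{t,x}}E$, and Lemma \ref{lem:Stokes} applied to (\ref{weak}) shows that
$$
E\le C\big[1+\|u(t_1)\|_{\rB}\big]+C\|u\|_{L^4((t_1,T)\times\bbT^2)}E\,.
$$
By (\ref{energy_bound}), the last term can be absorbed if $t_1$ is close to $T$. Thus $E$ stays bounded as $t_2\to T$, and (\ref{weak}) then bounds $u_t$ in $L^q_tW^{-1,q}_x$. This proves Proposition \ref{prop:velocity}. \qed

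\section{The regularity of the interface}\label{sec:curve}
We prove Theorem \ref{thm:curve}. We may assume $T-t_0\le1$, and we work with the lift of $\Gamma(t)$ to $\bbR^2$. Dilating space by $1/\varrho$ and time by $1/\varrho^2$ preserves the equation and multiplies $\|u\|_{L^q_tL^\infty_x}$ by $\varrho^{1-2/q}$.

\subsection{The Gaussian density}
For a constant center, (\ref{mono}) shows that
\begin{equation}\label{almost_mono}
\exp\Big(-\frac12\int_{t_0}^t\|u\|_{L^\infty}^2\,dt'\Big)\int_{\Gamma(t)}\rho\,ds\quad\text{is non-increasing.}
\end{equation}
It follows that $\Lambda(\Gamma(t))$ is bounded on $[t_0,T)$. Fix $x_0\in\bbR^2$, and take $t_*=T$ and $\xi=x_0$. By (\ref{almost_mono}) the \emph{density}
$$
\Theta=\lim_{t\to T}\int_{\Gamma(t)}\rho\,ds
$$
exists. Define
$$
\tau=-\log(T-t)\,,\qquad\wG(\tau)=e^{\tau/2}\big(\Gamma(t)-x_0\big)\,.
$$
Then (\ref{mono}) gives
\begin{equation}\label{defect}
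\int^\infty D(\tau)\,d\tau<\infty\,,\qquad D(\tau)=\int_{\wG(\tau)}\Big(H+\frac{x\cdot n}{2}\Big)^2e^{-|x|^2/4}\,ds\,.
\end{equation}

We call $x_0$ a \emph{limit point} if there are $t_k\to T$ and $x_k\in\Gamma(t_k)$ with $x_k\to x_0$. If $x_0$ is not a limit point, then $\Theta=0$. If it is, then $\Theta\ge1$. Indeed, the integral of the kernel centered at $(x_k,t_k)$ tends to $1$ as $t\to t_k$; apply (\ref{almost_mono}) to this kernel, let $k\to\infty$, and then let $t\to T$.

These statements also hold for any union of components. Densities add over components, by (\ref{almost_mono}) and dominated convergence. Consequently,
\begin{equation}\label{one}
\begin{array}{c}
\text{if $1\le\Theta<2$, then all components but one}\\
\text{avoid a fixed neighborhood of $x_0$ for $t$ near $T$.}
\end{array}
\end{equation}

\subsection{The limits of the rescaled curves}
We call a sequence $\tau_k\to\infty$ \emph{good} if $D(\tau_k)\to0$. The use of such time slices goes back to Ilmanen \cite{Ilmanen}.

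\begin{lemma}\label{lem:limits}
Let $\Theta>0$. Every good sequence has a subsequence for which one of the following holds.
\begin{enumerate}
\item $\Theta$ is an integer, and there is a line through the origin such that, for each $R$ and large $k$, $\wG(\tau_k)\cap B_R$ consists of $\Theta$ arcs which converge to this line in $C^1$.
\item $\Theta=\sqrt{2\pi/e}\in(1,2)$ and, for each $R\ge2$ and large $k$, $\wG(\tau_k)\cap B_R$ is one closed curve which converges in $C^1$ to the circle $|x|=\sqrt2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The length of $\wG(\tau_k)$ and the integral of $H^2$ are bounded on each ball. A closed curve of length $l$ has $\int H^2ds\ge4\pi^2/l$, so components meeting a given ball have length bounded below. Parametrize $\wG(\tau_k)$ by arclength, starting from any bounded sequence of its points. A subsequence converges in $C^1_{\rm loc}(\bbR)$, and weakly in $H^2_{\rm loc}(\bbR)$, to a curve with $H+x\cdot n/2=0$.

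On such a curve $He^{-|x|^2/4}$ is constant and $|H|\le|x|/2$. It is therefore either a line through the origin, or a bounded curve with $H\ne0$. In the second case the length bound forces the approximating components to be closed and of bounded length. They are simple, so the limit is closed with turning number $\pm1$, and hence convex. The only such solution is the circle $|x|=\sqrt2$, by Abresch \& Langer \cite{AL}.

Since $\wG(\tau_k)$ is embedded, two limits along the same subsequence cannot cross transversally. This excludes two different lines, and also a line together with the circle. Two different components cannot both converge to the circle. They would be nested, and the unscaled area between them would tend to zero, whereas by (\ref{area}) it is one of finitely many positive constants. In the case of a line the number of arcs is bounded, and it is constant along a subsequence. The value of $\Theta$ follows, because the bound for $\Lambda$ makes the tails of the Gaussian integrals uniformly small.
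\end{proof}

\subsection{The exclusion of multiple sheets}
\begin{lemma}\label{lem:sheets}
The density $\Theta$ is less than $2$.
\end{lemma}
\begin{proof}
Suppose not. Then $\Theta$ is an integer, and only case (1) of Lemma \ref{lem:limits} occurs. Let $K$ be a large number, to be fixed in Step 3.

\smallskip\noindent{\bf Step 1: the sheets are graphs at all late times.}
For every $R$,
$$
\int_{\wG(\tau)\cap B_R}H^2ds\le C_RD(\tau)+\int_{\wG(\tau)\cap B_R}(x\cdot n)^2ds\,.
$$
The last term is bounded, and it tends to zero along every good sequence. For each $\delta>0$, the measure of $\{D>\delta\}\cap[\tau,\tau+3]$ tends to zero by (\ref{defect}). Hence
\begin{equation}\label{Hsmall}
\int_\tau^{\tau+3}\int_{\wG(\tau')\cap B_R}H^2\,ds\,d\tau'\to0\qquad\text{as}\quad\tau\to\infty\,.
\end{equation}

Choose a good sequence with $\tau_k\in[2k,2k+1]$. In a large fixed ball, $\wG(\tau_k)$ consists of exactly $\Theta$ arcs, whose $C^1$ distance to some line $l_k$ through the origin tends to zero. Dilate the original flow parabolically by $e^{\tau_k/2}$ about $x_0$, and consider the times corresponding to $[\tau_k,\tau_{k+1}]$. This flow differs from $\wG(\tau)$ by a factor between $1$ and $e^{3/2}$. By (\ref{Hsmall}), Lemma \ref{lem:flat} applies to each of the $\Theta$ arcs, with $2K$ in place of $K$.

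The arcs thus remain disjoint graphs over $l_k$, with $C^1$ norms tending to zero, until time $\tau_{k+1}$. At that time they lie in the $\Theta$ arcs of $\wG(\tau_{k+1})$, one in each, and the angle between $l_k$ and $l_{k+1}$ tends to zero. Let $\vartheta(\tau)$ interpolate the directions of the $l_k$ linearly, so that $\vartheta'\to0$. In coordinates $(x,y)$ rotated by $\vartheta(\tau)$, and for all large $\tau$, the curve $\wG(\tau)$ then contains two graphs
$$
y=g_1(\tau,x)\quad\text{and}\quad y=g_2(\tau,x)\,,\qquad|x|<K\,.
$$
They satisfy $g_1<g_2$, vary continuously with $\tau$, and tend to zero in $C^1$.

\smallskip\noindent{\bf Step 2: the equation for the gap.}
In these coordinates the normal velocity is $H+\big(\frac12(x,y)+U\big)\cdot n$. Here $U$ is the sum of the rotated field $e^{-\tau/2}u$ and of $-\vartheta'(x,y)^\perp$, so that $\div U=0$. Each graph satisfies
$$
g_\tau=(\arctan g_x)_x+\frac12(g-xg_x)+U_2(x,g)-U_1(x,g)g_x\,.
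$$
The last two terms form the total $x$-derivative of a stream function along the graph. The difference of their values on $g_2$ and on $g_1$ is therefore $-\p_x\int_{g_1}^{g_2}U_1\,dy$. The gap $d=g_2-g_1$ solves
\begin{equation}\label{gap}
d_\tau=(\mathsf a\,d_x-\mathsf b\,d)_x-\frac x2\,d_x+\frac12\,d\,.
\end{equation}
The coefficient $\mathsf a$ is a difference quotient of $\arctan$, so $1/2\le\mathsf a\le1$ and $\mathsf a\to1$ uniformly. The coefficient $\mathsf b$ is the mean of $U_1$ across the gap, so
$$
|\mathsf b|\le\beta(\tau):=e^{-\tau/2}\|u\|_{L^\infty}+|\vartheta'|\,.
$$
Since $\int e^{-\tau}\|u\|_{L^\infty}^2d\tau=\int\|u\|^2_{L^\infty}dt<\infty$, we have $\int_\tau^{\tau+1}(\beta+\beta^2)\to0$.

\smallskip\noindent{\bf Step 3: the mean of $\log d$ grows.}
Let $\phi\in C_c^\infty(-K,K)$ satisfy $0\le\phi\le1$, $|\phi'|\le2$, and $\phi=1$ on $[-K+1,K-1]$. Put $\omega=e^{-x^2/4}$ and $P=\log d$. By (\ref{gap}),
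$$
P_\tau=(\mathsf aP_x-\mathsf b)_x+(\mathsf aP_x-\mathsf b)P_x-\frac x2P_x+\frac12\,.
$$
We multiply by $\phi^2\omega$ and integrate by parts:
\begin{align*}
\frac{d}{d\tau}\int P\phi^2\omega\,dx=\int\Big[&\mathsf a\,\phi^2P_x^2+\phi P_x\Big(\frac{(\mathsf a-1)x}{2}\,\phi-2\mathsf a\phi'-\mathsf b\phi\Big)\\
&+\mathsf b\phi\Big(2\phi'-\frac x2\phi\Big)+\frac12\phi^2\Big]\omega\,dx\,.
\end{align*}
Completing the square in $\phi P_x$, we obtain, with an absolute constant $C$,
$$
\frac{d}{d\tau}\int P\phi^2\omega\,dx\ge\frac12\int\phi^2\omega\,dx-C\int\phi'^2\omega\,dx-C\big(\|\mathsf a-1\|_{L^\infty}^2+\beta+\beta^2\big)\,.
$$
As $K\to\infty$, the sum of the first two terms on the right tends to $\sqrt\pi$. We fix $K$ so that it is at least $1$. Then $\int P\phi^2\omega\,dx\to+\infty$. But $d\le1$ for large $\tau$, so $P\le0$. This is a contradiction.
\end{proof}

\subsection{The points of density one}
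\begin{lemma}\label{lem:regular}
If $\Theta=1$, then in a neighborhood of $x_0$ and for $t$ near $T$, the curve $\Gamma(t)$ is a single graph, which is of class $\cH$ up to $t=T$.
\end{lemma}
\begin{proof}
Take a good sequence as in Lemma \ref{lem:limits}(1), with corresponding times $t_k$. Let $R_k\to\infty$ slowly, and put $\varrho_k=R_k\sqrt{T-t_k}$, so that $\varrho_k\to0$. Dilating parabolically by $1/\varrho_k$ about $(x_0,t_k)$ and rotating, we obtain flows $\Gamma_k(t)$ on $0\le t<R_k^{-2}$ with the following properties. The set $\Gamma_k(0)\cap B_{10}$ is one arc, which converges in $C^1$ to the horizontal diameter. The drifts $u_k$ tend to zero in $L^q_tL^\infty_x$, and the lengths in $B_{10}$ are bounded. By (\ref{one}), only one component meets $B_{10}$. We orient it so that $n\to e_2$ at $t=0$.

For a compactly supported vector field $Y$ we have $\frac d{dt}\int Y\cdot n\,ds=\int V\div Y\,ds$. Let $\phi\in C_c^\infty(B_{10})$ equal $1$ on $B_5$. Then
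\begin{align*}
\frac{d}{dt}\int\phi^2(1-n\cdot e_2)\,ds&=\int\Big[-\phi^2HV+2\phi V\,\nabla\phi\cdot(n-e_2)\Big]ds\\
&\le-\frac12\int\phi^2H^2ds+C\big(1+\|u_k\|^2_{L^\infty}\big)\,.
\end{align*}
The integral on the left is non-negative, its initial value tends to zero, and so does the length of the time interval. Hence $\iint_{B_5}H^2\to0$. Let $I_k(t)$ be the tracked arc which starts from $\Gamma_k(0)\cap\overline{B_3}$. By Lemma \ref{lem:flat}, it is a graph over $(-1,1)$, with $C^1$ norm tending to zero, on the whole time interval.

The rest of $\Gamma_k(t)$ does not meet $B_1$. To see this, take $\phi\in C_c^\infty(B_3)$ equal to $1$ on $B_2$. By (\ref{geo}),
$$
\frac d{dt}\int_{\Gamma_k\setminus I_k}\phi^2ds=\int_{\Gamma_k\setminus I_k}\big[-\phi^2HV+2\phi V\,\nabla\phi\cdot n\big]ds\le C\big(1+\|u_k\|_{L^\infty}^2\big)\,.
$$
So the length of $\Gamma_k\setminus I_k$ in $B_2$ tends to zero. A point of this set in $B_1$ would be joined within the set to an endpoint of $I_k$. By Lemma \ref{lem:move} these endpoints lie outside $B_2$, so this is impossible for large $k$.

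We return to the original scale. For any $\delta>0$, we have shown that near $x_0$ and on some interval $[t_1,T)$ the curve is a single graph $y=g(t,x)$ with $|g|+|g_x|\le\delta$. It satisfies
$$
g_t-g_{xx}=-\frac{g_x^2}{1+g_x^2}\,g_{xx}+u_2-u_1g_x\,.
$$
If $\chi(x)$ is a cut-off function, it follows that
$$
|(\chi g)_t-(\chi g)_{xx}|\le\delta^2|(\chi g)_{xx}|+C\big(1+\|u\|_{L^\infty}\big)\,.
$$
We apply $L^q_tL^p_x$ maximal regularity for the heat equation on $(t_1,t_2)\times\bbR$, where $t_2<T$. If $\delta$ is small in terms of $p$ and $q$, the first term on the right is absorbed. The resulting bound is independent of $t_2$.
\end{proof}

\subsection{The round points, and the end of the proof}
It remains to consider $\Theta=\sqrt{2\pi/e}$. By (\ref{one}), only one component comes near $x_0$. Given any sequence $\tau_k\to\infty$, by (\ref{defect}) there is a good sequence $\tau_k'\le\tau_k$ with $\tau_k-\tau_k'\to0$. At the times $\tau_k'$ the rescaled component converges to the circle, by Lemma \ref{lem:limits}. Moreover,
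$$
\int_{\tau_k'}^{\tau_k}\int_{\wG(\tau)\cap B_4}H^2\,ds\,d\tau\le C\int_{\tau_k'}^{\tau_k}(D+1)\,d\tau\to0\,.
$$
Lemma \ref{lem:move}, applied to the flow dilated by $e^{\tau_k'/2}$, shows that the rescaled component also converges to the circle at the times $\tau_k$. Thus it shrinks to the round point $x_0$, and its area tends to zero. In particular there are only finitely many such points in $\bbT^2$.

The limit points of the remaining components form a compact set in $\bbT^2$ which avoids the round points. By Lemmas \ref{lem:limits} and \ref{lem:sheets}, each of them has density one. Finitely many of the neighborhoods in Lemma \ref{lem:regular} therefore contain these components for $t$ near $T$. So they extend to $t=T$ as an embedded family of class $\cH$. In particular, the contractible ones among them enclose positive area at time $T$. This proves Theorem \ref{thm:curve}. \qed

\section{The existence of a global solution}\label{sec:global}
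\subsection{The continuation argument}
Let $[0,T)$ be the maximal interval on which a solution exists and no component disappears. By Proposition \ref{prop:local}, this solution is unique. It is smooth for $0<t<T$, because the existence time in that proposition is locally uniform.

Suppose that $T<\infty$. By Proposition \ref{prop:velocity}, $u$ is of class $\cU$ up to time $T$, so Theorem \ref{thm:curve} applies. If no enclosed area tended to zero, then $u(T)$ would belong to $\rB$, and $\Gamma(T)$ would be embedded and of class $B^{2-2/q}_{p,q}$. Proposition \ref{prop:local} would then continue the solution, contrary to maximality. By (\ref{area}) we conclude that $T=\min_ja_j/2\pi$, where the minimum is over the contractible components, and that $T=\infty$ if there are none.

If $T$ is finite, the components of least area disappear at round points. The others form an embedded curve which separates the limiting phases, and we restart from it and from $u(T)$. If no component is left, Sections \ref{sec:local} and \ref{sec:est} apply without the terms involving the interface. After finitely many restarts the solution is defined on $[0,\infty)$. Any other solution agrees with it up to the first disappearance, at that time by continuity, and then for all time by induction. This proves Theorem \ref{thm:main} except for assertion (4).

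\subsection{The large-time behavior}
Let $f^\pm=0$. The mean of $u$ is conserved, and after a Galilean transformation we may assume that it is zero. For large $t$ no component is contractible. The vector $\int_{\Gamma_j}X_s\,ds$ is then a fixed non-zero element of $\mathbb Z^2$. Let $l_j$ be its length, and let $L_j$ be the length of $\Gamma_j$. With $\overline{X_s}$ the mean of $X_s$, Wirtinger's inequality gives
$$
0\le L_j-l_j\le L_j-\frac{l_j^2}{L_j}=\int_{\Gamma_j}|X_s-\overline{X_s}|^2ds\le\frac{L_j^2}{4\pi^2}\int_{\Gamma_j}H^2ds\,.
$$
The lengths are bounded by (\ref{energy}). By Poincar\'e's inequality and (\ref{energy}) again, the quantity $\frac12\|u\|_{L^2}^2+\sigma\sum_j(L_j-l_j)$ decays exponentially.

It follows that $\Gamma_j(t)$ is within Hausdorff distance $C(L_j-l_j)^{1/2}$ of some closed geodesic in its homotopy class. To locate this geodesic, take the $x_1$-axis in its direction. The time derivative of $\int x_2\,dx_1$, taken over one period of the lift, is $\pm\int_{\Gamma_j}(H+u\cdot n)\,ds$. The first part vanishes, because a non-contractible simple closed curve on $\bbT^2$ has turning number zero. The second part vanishes, because $u$ has a periodic stream function. Hence the mean height of $\Gamma_j(t)$ is constant, and $\Gamma_j(t)$ converges exponentially to the geodesic at that height. This completes the proof of Theorem \ref{thm:main}. \qed

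\appendix
\section{Proof of Lemma \ref{lem:Stokes}}\label{app:Stokes}
Let $\bar\mu=\max\{\mu^+,\mu^-\}$. If $\mu\equiv\bar\mu$ and $F_2=0$, the assertions are the maximal regularity estimates for the heat equation, because $\bbP$ commutes with $\Delta$ and is bounded on $L^q$.

For a field $\mathsf S$ of symmetric matrices, let $\mathcal K\mathsf S=\bar\mu\Def v$, where $v_t-\bar\mu\Delta v=\bbP\div\mathsf S$ and $v(0)=0$. The energy identity gives $\bar\mu\|\Def v\|_{L^2_{t,x}}^2\le\|\mathsf S\|_{L^2_{t,x}}\|\Def v\|_{L^2_{t,x}}$, so $\mathcal K$ has norm at most $1$ on $L^2_{t,x}$. It is also bounded on $L^4_{t,x}$. By interpolation, its norm on $L^q_{t,x}$ is at most $1+o(1)$ as $q\downarrow2$. We choose $q_0$ so that, for $2\le q<q_0$, the product of this norm with $1-\min\{\mu^+,\mu^-\}/\bar\mu$ is less than $1$.

Let $v_1$ be the solution with constant viscosity $\bar\mu$ and data $F_1$, $v_0$. For $F_2=0$, the equation with viscosity $\mu$ is equivalent to
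$$
\mathsf D=\bar\mu\Def v_1+\mathcal K\big((\mu/\bar\mu-1)\mathsf D\big)\,,\qquad\mathsf D=\bar\mu\Def v\,.
$$
This is solved by a Neumann series in $L^q_{t,x}$, and the solution is unique in $L^2_{t,x}$. The estimates for constant viscosity, with the additional force $\div((\mu/\bar\mu-1)\mathsf D)$, now give the lemma for $F_2=0$.

Finally, let $v_2$ solve the constant viscosity problem with force $F_2$ and zero initial value. For $t\le1$, the heat semigroup maps $L^\ell$ to $W^{1,q}$ with norm at most $Ct^{-1/2-1/p}$, and $L^\ell$ to $L^r$ with norm at most $Ct^{-2/p}$. Put $\ve=\frac12-\frac1p-\frac1q$. The norms of these two functions of $t$ in $L^{q'}(0,T)$ and in $L^{(q/2)'}(0,T)$ are $CT^\ve$ and $CT^{2\ve}$, respectively. By Young's inequality, $\|v_2\|_{\cX}\le CT^\ve\|F_2\|_{L^{q/2}_tL^\ell_x}$. The case already proved applies to $v-v_2$, with force $F_1+\div((\mu-\bar\mu)\Def v_2)$. \qed

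\section{Proofs of Lemmas \ref{lem:move} and \ref{lem:flat}}\label{app:arcs}
\begin{proof}[Proof of Lemma {\rm\ref{lem:move}}]
We argue on an initial time interval on which $I(t)\subset B_{R+1}$. By (\ref{geo}), the length of a tracked subarc changes by at most $\iint|HV|\le\ve$. Let $\delta=\ve^{1/3}$, and let $I'$ be a tracked subarc of initial length $\delta$ which contains a given point $x_*\in I(0)$. Its length stays between $\delta/2$ and $2\delta$. Since
$$
\frac d{dt}\int_{I'}(X-x_*)\,ds=\int_{I'}\big[Vn-(X-x_*)HV\big]ds\,,
$$
we have
$$
\Big|\int_{I'(t)}(X-x_*)\,ds\Big|\le\delta^2+(2\delta\ve)^{1/2}+C\ve\le C\delta^2.
$$
The centroid of $I'(t)$, and hence all of $I'(t)$, lies within $C\delta$ of $x_*$. If $\ve_0$ is small, then by continuity $I(t)$ never leaves $B_{R+1}$.
\end{proof}

\begin{proof}[Proof of Lemma {\rm\ref{lem:flat}}]
The hypotheses give $\iint_{B_{K+4}}V^2\to0$. By Lemma \ref{lem:move}, $I=I_k(t)$ stays uniformly close to the segment, its length is bounded, and its endpoints lie on opposite sides of the strip $\{|x_1|\le K+1\}$. Orient $I$ from left to right. Let $\theta$ be the continuous real-valued tangent angle which is close to $0$ at $t=0$. Fix $\delta\in(0,1/2)$, and let $k$ be so large that $|\theta|\le\delta$ at $t=0$. We show by De Giorgi's iteration that $|\theta|\le2\delta$ on $I\cap\{|x_1|<K\}$ for large $k$.

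Choose cut-off functions $0\le\phi_j(x_1)\le1$, $j\ge0$, supported in $(-K-1,K+1)$, with $|\phi_j'|\le C2^j$, and such that $\phi_j=1$ on $[-K,K]$ and on the support of $\phi_{j+1}$. Put
$$
w_j=\big(\theta-\delta(2-2^{-j})\big)_+\,,\qquad v_j=w_j\phi_j\,,\qquad\beta(t)=\|u_k(t)\|_{L^\infty}\,.
$$
We omit the index $j$ for a moment, and write $\mathbf 1$ for the characteristic function of $\{w>0\}$. By (\ref{geo}) and an integration by parts,
$$
\frac{d}{dt}\int_Iv^2ds=\int_I\Big[-(2\cdot\mathbf 1+w^2)\phi^2HV-4w\phi\phi_sV+2w^2\phi V\,\nabla\phi\cdot n\Big]ds\,.
$$
Since $|V-H|\le\beta$ and $w_s=\mathbf 1H$, Young's inequality gives
\begin{equation}\label{DG}
\frac{d}{dt}\int_Iv^2ds+\frac12\int_Iv_s^2\,ds\le C\int_Iw^2|\nabla\phi|^2ds+C\beta^2\int_I(\mathbf 1+w^2)\phi^2ds\,.
\end{equation}
Note that $v_j=0$ at $t=0$. Let
$$
E_j=\sup_t\int_Iv_j^2\,ds+\iint_I(\p_sv_j)^2\,ds\,dt\,.
$$

We first show that $E_0\to0$ as $k\to\infty$. The oscillation of $w_0$ on $I$ is at most $C\|H\|_{L^2(I)}$, and $\int_I\phi_0^2\,ds\ge1$. Hence $\sup_Iw_0^2\le C\int_I(v_0^2+H^2)\,ds$. For $j=0$, the right-hand side of (\ref{DG}) is therefore at most
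$$
C(1+\beta^2)\int_Iv_0^2\,ds+C\int_IH^2ds+C\beta^2,
$$
and Gronwall's inequality gives $E_0\to0$.

Next, put $\kappa=4(1-2/q)>0$. At a point of the support of $\phi_{j+1}$ where $w_{j+1}>0$, we have $v_j\ge\delta2^{-j-1}$ and $v_j\ge w_{j+1}$. For the index $j+1$, the right-hand side of (\ref{DG}) is thus at most
$$
C_\delta2^{(2+\kappa)j}(1+\beta^2)\int_Iv_j^{2+\kappa}ds\le C_\delta2^{(2+\kappa)j}(1+\beta^2)\|v_j\|_{L^\infty(I)}^\kappa E_j\,.
$$
Since $\|v_j\|^2_{L^\infty}\le2\|v_j\|_{L^2}\|\p_sv_j\|_{L^2}$, we have $\|v_j\|_{L^4_tL^\infty}\le CE_j^{1/2}$. Because $2/q+\kappa/4=1$, H\"older's inequality in time yields
$$
E_{j+1}\le C_\delta\,2^{(2+\kappa)j}E_j^{1+\kappa/2}\,.
$$
For large $k$, $E_0$ is so small that this recursion forces $E_j\to0$. Hence $\theta\le2\delta$ on $I\cap\{|x_1|<K\}$. Reflecting in the $x_1$-axis gives $\theta\ge-2\delta$.

Within the strip $\{|x_1|<K\}$, the coordinate $x_1$ is therefore strictly increasing along $I$. The arc crosses the strip exactly once, as a graph of slope at most $\tan2\delta$. Since $\delta$ was arbitrary, the lemma follows.
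\end{proof}

\end{document}
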